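\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,total={170mm,250mm}]{geometry}
\usepackage{parskip}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title{Smooth Liv\v{s}ic theory near conservative systems with isometric center}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the cohomological equation over accessible partially hyperbolic $C^\infty$ diffeomorphisms whose center bundle has arbitrary dimension. We prove that continuous solutions with smooth data are smooth as soon as the growth rates of the center derivative and of the Jacobian lie below an explicit positive threshold. The proof combines a compactness argument for normalized polynomial approximation errors with a Jackson-type estimate on thin cylinders around stable leaves. As an application, the smooth Liv\v{s}ic theorem holds for all accessible maps in a $C^1$ neighborhood of any conservative system with isometric center, where earlier results give only finitely many derivatives.
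{\em MSC2020: Primary 37D30, 37A20; Secondary 41A10, 41A17, 41A63}.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

This article concerns the regularity of solutions $\Phi:M\to\R$ of the cohomological equation
\begin{equation}\label{eq:coh}
\Phi\circ f-\Phi=\phi ,
\end{equation}
where $f$ is a partially hyperbolic diffeomorphism of a closed connected manifold $M$ and both $f$ and $\phi$ are of class $C^\infty$. The equation governs invariant densities, time changes, and linearized conjugacy problems. In each case one wants to know that a continuous solution is automatically smooth.

For Anosov diffeomorphisms there is a complete theory. Liv\v{s}ic \cite{Liv72} identified the obstructions to solvability, and de la Llave, Marco, and Moriy\'on \cite{LMM86} proved that continuous solutions are smooth. A solution is always smooth along stable and unstable leaves, and Journ\'e's lemma \cite{Jou88} turns this into smoothness on $M$. For microlocal approaches we refer to Rauch and Taylor \cite{RT05} and to the recent work of Lefeuvre and Potrie \cite{LP26}. A finitary form of Journ\'e's lemma is due to DeWitt, Durham, Marshall Reber, and O'Hare \cite{DDMO26}.

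In the presence of a center bundle the two foliations no longer span the tangent space. Examples of Veech \cite{Vee86} and Dolgopyat \cite{Dol05}, which are not accessible, show that regularity can then be lost. Katok and Kononenko \cite{KK96} found the obstructions for locally accessible systems, but obtained smooth solutions only when the stable and unstable bundles are $C^\infty$. The work closest to ours is that of Wilkinson \cite[Thm.~A]{Wil13}. She proved that, for accessible $f$, continuous solutions are H\"older continuous, and that they are $C^r$ if $f$ is strongly $r$-bunched. Roughly, this means that the hyperbolic rates exceed $r$ times the center rates. It yields smooth solutions when the center is isometric, as for frame flows and compact group extensions of Anosov diffeomorphisms. For a perturbation of such a system, however, it yields only finitely many derivatives as soon as one center Lyapunov exponent is nonzero. To our knowledge it has remained open whether the $C^\infty$ theory survives perturbation. Our aim is to show that it does whenever the unperturbed system preserves volume, whatever the dimension of the center.

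Our main tool comes from approximation theory. Morin, Schneider, and Schneider \cite{MSS25}, building on Dekel and Leviatan \cite{DL04}, proved a Jackson inequality on space-time cylinders by the following scheme. Normalized approximation errors are compact because of Marchaud's inequality, even when the underlying geometry varies. Their limit is a polynomial in each group of variables separately, hence a polynomial, and this contradicts the normalization. (Simon's proof of the Schauder estimates \cite{Sim97} is in a similar spirit.) We apply this scheme to the stable, unstable, and center variables. Only the last group causes difficulties, and we treat it by showing that the limit looks the same at all points of $M$.

The idea of deriving regularity from homogeneity is taken from \cite{Wil13}. There it rests on $C^r$ holonomies, and this is where $r$-bunching is spent. We use only linear holonomies. We regard a thin neighborhood of a stable leaf as a space-time cylinder, with the stable variable as time. The approximation error is then essentially a polynomial in time, so it is nearly constant away from a thin exceptional set, and a volume argument provides orbits that leave this set. The degree of the polynomial grows with the regularity under consideration, but the exponent that measures the exceptional set does not. For this reason a single threshold works for all orders of differentiability.

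We write $a\lesssim b$ or $a=O(b)$ if $|a|\le cb$. The constant $c$ may depend on $M,f,\phi,\Phi$ and on parameters shown as subscripts, but never on base points or on the scale $\rho$ introduced below. The polynomials of degree less than $k$ are denoted by $\Pi^k$.

\subsection{Main results}

Let $d=\dim M$. We consider $C^\infty$ diffeomorphisms $f$ with a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$, where $E^s,E^u\ne0$, such that for some $C\ge1$, some $0<\eps<\lambda\le\Lambda$, and all $n\in\N$,
\begin{equation}\label{eq:rates}
\begin{gathered}
\|Df^{n}|_{E^s}\|,\ \|Df^{-n}|_{E^u}\|\le Ce^{-\lambda n},\qquad \|Df^{\pm n}\|\le Ce^{\Lambda n},\\
\|Df^{\pm n}|_{E^c}\|\le Ce^{\eps n},\qquad |\det Df^{\pm n}|\le Ce^{\eps n}.
\end{gathered}
\end{equation}
The bundles $E^s$ and $E^u$ are tangent to foliations $W^s$ and $W^u$. The map $f$ is \textbf{accessible} if any two points are joined by a path made of finitely many arcs in leaves of these foliations.

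\begin{thm}[Smooth Liv\v{s}ic regularity]\label{thm:main}
Let $f$ be accessible and satisfy \eqref{eq:rates} with
\begin{equation}\label{eq:threshold}
\eps\le 10^{-7}\,\frac{\lambda^4}{(d\Lambda)^3}.
\end{equation}
Then, for every $\phi\in C^\infty(M)$, every continuous solution of \eqref{eq:coh} belongs to $C^\infty(M)$.
\end{thm}

We assume neither dynamical coherence nor any local or quantitative form of accessibility. Since the threshold is positive, we obtain the following.

\begin{cor}[Perturbations]\label{cor:pert}
Let $f_0$ be a volume-preserving partially hyperbolic diffeomorphism such that $Df_0|_{E^c}$ is isometric or, more generally, $\sup_M\|Df_0^{\pm n}|_{E^c}\|$ grows subexponentially. Then $f_0$ has a $C^1$ neighborhood $\mathcal U$ in $\operatorname{Diff}^\infty(M)$ such that the conclusion of Theorem \ref{thm:main} holds for every accessible $f\in\mathcal U$.
\end{cor}

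This covers time-one maps of frame flows in negative curvature, compact group extensions of volume-preserving Anosov diffeomorphisms, and partially hyperbolic affine maps of compact homogeneous spaces. The perturbation $f$ need not preserve volume, and $f_0$ need not be accessible. By \cite{DW03}, the accessible maps contain a $C^1$ open and dense subset of $\mathcal U$.

To a pair of points with $y\in W^s(x)$ or $y\in W^u(x)$ one assigns, respectively,
\begin{equation}\label{eq:pcf}
\sum_{i\ge0}\big(\phi(f^ix)-\phi(f^iy)\big)\qquad\text{or}\qquad \sum_{i\ge1}\big(\phi(f^{-i}y)-\phi(f^{-i}x)\big).
\end{equation}
The sums of these numbers along closed paths are the \textbf{periodic cycle functionals} of \cite{KK96}.

\begin{cor}[Cohomological stability]\label{cor:stab}
Let $f$ be as in Theorem \ref{thm:main} and $\phi\in C^\infty(M)$.
\begin{enumerate}[label=(\roman*)]
\item We have $\phi=\Phi\circ f-\Phi+c$ with $\Phi\in C^\infty(M)$ and $c\in\R$ if and only if all periodic cycle functionals vanish on $\phi$. In particular, $\Phi\mapsto\Phi\circ f-\Phi$ has closed range in $C^\infty(M)$.
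\item If $f$ preserves volume, every measurable solution of \eqref{eq:coh} agrees almost everywhere with a smooth one.
\end{enumerate}
\end{cor}

\begin{rem}
Accessibility cannot be omitted, as the product of an Anosov map with the identity shows. The constant in \eqref{eq:threshold} has not been optimized. We do not decide whether the conclusion holds for all accessible partially hyperbolic diffeomorphisms, without any condition on the center rates or the Jacobian.
\end{rem}

The first part of the argument does not involve the dynamics and has a consequence of its own. A foliation has \textbf{uniformly smooth leaves} if its tangent bundle is continuous and its leaves are locally graphs with uniform bounds on the derivatives of each order. A function is \textbf{uniformly smooth} along it if its leafwise derivatives of each order are bounded.

\begin{thm}[Journ\'e's lemma for several foliations]\label{thm:journe}
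Let $W_1,\dots,W_l$ be foliations of $M$ with uniformly smooth leaves and $TW_1+\dots+TW_l=TM$. A continuous function that is uniformly smooth along each $W_i$ is smooth.
\end{thm}

The case of two transverse foliations is \cite{Jou88}, and iterating it requires joint integrability. In \cite{RT05} any number of foliations is allowed, but they must be absolutely continuous with leafwise smooth densities.

\subsection{Preliminaries}\label{sec:prelim}

We embed $M$ in $\R^{2d+1}$ and use the induced metric. Replacing $f$ by an iterate does not change the foliations, and $\Phi$ still solves an equation \eqref{eq:coh} with smooth data. After passing to a high iterate we may therefore assume that \eqref{eq:rates} holds with $C=1$ and that \eqref{eq:threshold} holds with $2\cdot10^{-7}$ in place of $10^{-7}$. We put
\begin{equation}\label{eq:const}
\theta:=\frac{\lambda}{3\Lambda},\qquad \eta:=\frac{\theta}{600d^2},\qquad m:=\Big\lfloor\frac{30d}{\theta^2}\Big\rfloor,\qquad\text{so that}\qquad \eps\le\frac{\eta\lambda}{10m}.
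\end{equation}
We write $d_s,d_c,d_u$ for the dimensions of the bundles, $E^{cu}:=E^c\oplus E^u$, $W^s_r(x)$ for the closed ball of radius $r$ in the leaf, and $|\cdot|$ for the leaf volume. Let $\Phi$ be a continuous solution of \eqref{eq:coh}. We use the following known facts and their counterparts for $W^u$ and $f^{-1}$.

\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} The foliation $W^s$ has uniformly smooth leaves \cite{HPS77}, and $\Phi$ is uniformly smooth along it. Indeed, $\Phi(y)-\Phi(x)$ equals the series \eqref{eq:pcf}, whose leafwise derivatives converge geometrically; see \cite{LMM86,Wil13}.
\item\label{P2} The three bundles and the local stable holonomies are $\theta$-H\"older, because $\eps-\lambda+\theta\Lambda<0$ \cite{HPS77,PSW97}. In particular, if $y\in W^s_1(x)$ and $x'$ is close to $x$, there is $y'\in W^s_2(x')$ with $|y-y'|\lesssim|x-x'|^\theta$.
\item\label{P3} The foliation $W^s$ is absolutely continuous with bounded densities \cite{BP74}, so $\vol(O)\lesssim\sup_z|O\cap W^s_1(z)|$ for open $O\subset M$. On each $W^s_2(z)$, the leafwise Jacobian of $f^n$, $n\ge0$, varies by at most a factor independent of $n$ and $z$.
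\item\label{P4} Let $\pr^c_z$ and $\pr^u_z$ be the orthogonal projections of $\R^{2d+1}$ onto $E^c(z)$ and $E^u(z)$. For $y\in W^s_2(x)$ the \textbf{linear holonomy}
\[
H_{x,y}:=\lim_{n\to\infty}Df^{-n}\circ\pr^c_{f^ny}\circ\, Df^n:\ E^c(x)\to E^c(y)
\]
exists as a uniform limit, since consecutive terms differ by $O(e^{(2\eps-\lambda\theta)n})$; cf.\ \cite{ASV13}. It is continuous in $(x,y)$, and its norm is bounded by some $C_H\ge1$.
\item\label{P5} The function $\Phi$ is H\"older continuous on $M$ \cite[Thm.~A, Part~II]{Wil13}.
\end{enumerate}

A \textbf{$q$-path} is a tuple $\gamma=(x_0,\dots,x_q)$ with $x_{i+1}\in W^s_1(x_i)$ or $x_{i+1}\in W^u_1(x_i)$, the type of each leg being specified. The $q$-paths form a compact set, on which the composition $H_\gamma$ of the linear holonomies is continuous. The next lemma is well known, cf.\ \cite{ASV13}.

\begin{lem}\label{lem:access}
Let $f$ be accessible and $o\in M$. There is $q\in\N$ such that every point is joined to $o$ by a $q$-path.
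\end{lem}
\begin{proof}
The endpoints of the $l$-paths from $o$ form compact sets whose union over $l$ is $M$. By Baire's theorem, one of them contains a nonempty open set $O$. The points reached from $O$ by $i$ legs of length less than $1$ form open sets that increase to $M$. By compactness, one of these equals $M$.
\end{proof}

We proceed as follows. In Section \ref{sec:approx} we construct limits of normalized approximation errors, prove Theorem \ref{thm:journe}, and establish the estimate on cylinders. In Section \ref{sec:transport} we show that the limits are invariant under the linear holonomies. Section \ref{sec:proofs} contains the proofs of the remaining main results. Two technical proofs are postponed to Appendix \ref{sec:app}.

\section{Approximation at critical scales}\label{sec:approx}

In this section $\Phi$ is any H\"older continuous function on $M$ that is \emph{not} smooth, and $\eta,\theta$ are any numbers with $0<8\eta\le\theta\le1$. We extend $\Phi$ to $\R^{2d+1}$ as $\chi\cdot(\Phi\circ\pi)$. Here $\pi$ is a smooth retraction of a tubular neighborhood onto $M$, and $\chi$ is a smooth cutoff with compact support in that neighborhood and equal to $1$ near $M$.

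\subsection{Moduli of smoothness and tangents}

Let $\Delta_h^k$ be the $k$-th difference with step $h$ and $\omega_k(g,t):=\sup_{|h|\le t}\|\Delta_h^kg\|_\infty$. If $\omega_{b+1}(\Phi,t)=O(t^b)$, then $\Phi\in B^b_{\infty,\infty}\subset C^{b-1}$. Hence we can fix $b\in\N$ such that $\omega:=\omega_{b+1}(\Phi,\cdot)$ satisfies $\limsup_{t\to0}t^{-b}\omega(t)=\infty$. We also fix $\alpha\in(0,1)$ with $\omega(t)\lesssim t^{2\alpha}$ and put $\nu(t):=\max(t^\alpha,t^b)$. The following is a version of the classical selection of P\'olya peaks.

\begin{lem}\label{lem:peaks}
There is a sequence $\rho\to0$ along which $A:=\omega(\rho)$ satisfies
\[
\omega(t\rho)\le\nu(t)A\quad\text{for all }t>0,\qquad\text{and}\qquad \rho^b\lesssim A .
\]
\end{lem}
\begin{proof}
Choose $\tau\to0$ with $\tau^{-b}\omega(\tau)\to\infty$. The continuous function $t\mapsto\omega(t)/\nu(t/\tau)$ tends to zero at $0$ and at $\infty$, so it attains its maximum at some $\rho$. As $\nu(ts)\le\nu(t)\nu(s)$, the first inequality follows, and $t=1/\rho$ gives the second. Finally, either $\rho\le\tau$ or $\rho^{-b}\omega(\rho)\ge\tau^{-b}\omega(\tau)$. Since $\omega$ is bounded, $\rho\to0$.
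\end{proof}

From now on $\rho$ runs through this sequence and is assumed to be small. We pass to subsequences freely and often suppress the dependence on $\rho$. We put $N:=\lceil(b+1)/\eta\rceil$, so that $\rho^{\eta N}=o(A)$.

\begin{defi}
A smooth map $g=g_\rho$ on a fixed compact convex set has \textbf{order $k$} if
\[
\|D^rg\|_\infty\lesssim_r\rho^{\eta(r-k)}\qquad\text{for every }r\in\N_0 .
\]
\end{defi}

\begin{rem}\label{rem:order}
The product rule, the chain rule, and Taylor's formula give the following.
\begin{enumerate}[label=(\roman*)]
\item Order $k$ implies order $k+1$. Polynomials of degree at most $k$ with bounded coefficients have order $k$. Orders add under multiplication.
\item If $G$ has order $k$ and $g$ has order $1$, then $G\circ g$ has order $k$. If $g$ has order $0$, so does $G\circ g$ for any fixed $G$ that is smooth near a fixed compact set containing the values of $g$.
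\item A function of order $k$ differs by $O(\rho^{\eta N})=o(A)$ from its Taylor polynomial in $\Pi^{k+N}$.
\end{enumerate}
\end{rem}

\begin{lem}\label{lem:tangent}
Let $x_\rho\in\R^{2d+1}$. Along a subsequence there are polynomials $P_\rho\in\Pi^{b+1}$ with bounded coefficients and a continuous function $R$ such that, locally uniformly in $z$,
\begin{equation}\label{eq:tangent}
\Phi(x_\rho+\rho z)=P_\rho(z)+AR(z)+o(A),\qquad\text{and}\qquad \omega_{b+1}(R,t)\le\nu(t).
\end{equation}
\end{lem}
\begin{proof}
By Whitney's inequality on balls \cite{DL04}, for every $T\ge1$ the function $\Phi(x_\rho+\rho\,\cdot)$ is within $O_T(A)$ of an element of $\Pi^{b+1}$ on $\{|z|\le T\}$. Let $P_\rho$ be the polynomial for $T=1$. It has bounded coefficients, and by the equivalence of norms on $\Pi^{b+1}$ it serves for every $T$. Thus the functions $R_\rho:=A^{-1}(\Phi(x_\rho+\rho\,\cdot)-P_\rho)$ are locally uniformly bounded, and $\omega_{b+1}(R_\rho,t)\le\nu(t)$. Marchaud's inequality on balls \cite{JS77} shows that they are locally equicontinuous. We conclude with the Arzel\`a--Ascoli theorem.
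\end{proof}

We call $R$ a \textbf{tangent at} $(x_\rho)$. If $(x'_\rho-x_\rho)/\rho\to z$, then $R(z+\cdot)$ is a tangent at $(x_\rho')$. When $x_\rho\in M$ and $x_\rho\to x$, every $z\in T_xM$ arises in this way with $x_\rho'\in M$. Moreover, if $g$ has order $1$ and converges uniformly to $g_\infty$, then
\begin{equation}\label{eq:compose}
\Phi(x_\rho+\rho g)=G+A\,R\circ g_\infty+o(A),\qquad\text{where }G=P_\rho\circ g\text{ has order }b .
\end{equation}

\begin{lem}\label{lem:nontrivial}
There are points $x_\rho\in M$ with $x_\rho\to x$ and a tangent at $(x_\rho)$ whose restriction to $T_xM$ is not a polynomial.
\end{lem}
\begin{proof}
Choose $\xi_\rho\to\xi$ and $h_\rho\to h$ with $|h_\rho|\le1$ and $|\Delta^{b+1}_{\rho h_\rho}\Phi(\xi_\rho)|\ge A/2$. A tangent $\tilde R$ at $(\xi_\rho)$ has $\Delta_h^{b+1}\tilde R(0)\neq0$. Since polynomials of degree greater than $b$ violate the growth bound in \eqref{eq:tangent}, $\tilde R$ is not a polynomial. Let $R$ be a tangent at $x_\rho:=\pi(\xi_\rho)$. We have $\pi(\xi_\rho+\rho\,\cdot)=x_\rho+\rho g$, where $g$ has order $1$ and tends to $D\pi(\xi)$, and $\chi(\xi_\rho+\rho\,\cdot)$ has order $0$. By \eqref{eq:compose} and Remark \ref{rem:order}, $\tilde R-\chi(\xi)\,R\circ D\pi(\xi)$ is a locally uniform limit of elements of $\Pi^{b+N}$, hence a polynomial. As $D\pi(\xi)$ takes values in $T_xM$, the assertion follows.
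\end{proof}

\begin{lem}\label{lem:separate}
Let $R$ be a tangent at points $x_\rho\in M$ with $x_\rho\to x$.
\begin{enumerate}[label=(\roman*)]
\item If $\Phi$ is uniformly smooth along a foliation $W$ with uniformly smooth leaves, then $t\mapsto R(z+tv)$ belongs to $\Pi^{b+N}$ for all $z\in T_xM$ and $v\in T_xW$.
\item If, for some $k$, the function $t\mapsto R(z+tv)$ belongs to $\Pi^k$ for all $z\in T_xM$ and all $v$ in a basis of $T_xM$, then $R$ is a polynomial on $T_xM$.
\end{enumerate}
\end{lem}
\begin{proof}
For (i) we may assume $z=0$ by moving the base points. Take curves $\gamma_\rho$ in the leaves, with uniformly bounded derivatives, $\gamma_\rho(0)=x_\rho$, and $\gamma_\rho'(0)\to v$. On bounded intervals, $\gamma_\rho(\rho t)=x_\rho+\rho g(t)$, where $g$ has order $1$ and $g(t)\to tv$. Since $t\mapsto\Phi(\gamma_\rho(\rho t))$ has order $0$, the claim follows from \eqref{eq:compose} and Remark \ref{rem:order}(iii). Part (ii) follows by Lagrange interpolation in one coordinate after the other.
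\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:journe}]
Let $x,y$ be close. Decompose $\exp_x^{-1}y$ into components of size $O(|x-y|)$ in the spaces $T_xW_i$, and follow the foliations accordingly, one after the other. By the continuity of the tangent bundles, this path of length $O(|x-y|)$ ends within $|x-y|/2$ of $y$. Iterating and using the continuity of the function, we see that it is Lipschitz. If it were not smooth, Lemmas \ref{lem:nontrivial} and \ref{lem:separate} would contradict each other.
\end{proof}

\subsection{Jackson-type estimate on foliated cylinders}

Let $B\subset\R^{d_s}$ and $V\subset\R^{d-d_s}$ be the closed unit balls. We need an elementary bound for logarithmic derivatives, which is proved in Appendix \ref{sec:app}. What matters is that the power of $T$ does not depend on the degree.

\begin{lem}\label{lem:zeros}
Let $p$ be a polynomial of degree less than $N$ on $\R^{d_s}$ with values in a normed space, and let $T\ge1$. There is a set $X\subset B$ of measure $|X|\lesssim_{N,d}T^{-1}$ such that
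\[
\|p(w)-p(w_0)\|\lesssim_{N,d}T|w-w_0|\,\|p(w_0)\|\qquad\text{for }w_0\in B\setminus X,\quad |w-w_0|\le T^{-1}.
\]
\end{lem}

\begin{defi}
A \textbf{foliated cylinder} consists of a function $F=F_\rho$ on $B\times3V$ and maps $\ell_v:B\to2V$, $v\in V$, such that $\ell_v(0)=v$ and both $\ell_v$ and $F(\cdot,\ell_v(\cdot))$ have order $0$, uniformly in $v$. A \textbf{cross-section near} $w_0\in B$ is a map $\Gamma=(\Gamma_1,\Gamma_2):2V\to B\times3V$ of order $1$ with
\[
|\Gamma_1(v)-w_0|\le\rho^{\theta/4}\qquad\text{and}\qquad\Gamma_2(v)=v+O(\rho^\eta).
\]
\end{defi}

The graphs of the $\ell_v$ are the leaves of the cylinder. They satisfy $\ell_v(w)=v+O(\rho^\eta)$, and no regularity in $v$ is assumed. We put $K:=b+N(N+1)$.

\begin{thm}\label{thm:cylinder}
For every foliated cylinder there is a set $X\subset B$ with $|X|\lesssim_{N,d}\rho^{\theta/8}$ and the following property. Let $\Gamma,\Gamma'$ be cross-sections near the same point $w_0=w_0(\rho)\in B\setminus X$. Suppose that, uniformly on $2V$,
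\begin{equation}\label{eq:sections}
F\circ\Gamma=G+AU+o(A),\qquad F\circ\Gamma'=G'+AU'+o(A),
\end{equation}
where $G,G'$ have order $b$ and $U,U'$ are continuous and independent of $\rho$. Then $U-U'$ agrees on $V$ with an element of $\Pi^K$.
\end{thm}

\begin{proof}
As in \cite{Jou88}, we interpolate at nodes that move with the leaves. For $k\in\{b,b+N,\dots,b+N^2\}$ fix nodes $v_i\in V$ that are unisolvent for $\Pi^k$. Let $I_k(w,\cdot)\in\Pi^k$ interpolate $F(w,\cdot)$ at the points $\ell_{v_i}(w)$. These points are $O(\rho^\eta)$-close to the $v_i$, so the interpolation operators are uniformly bounded. By Remark \ref{rem:order}, the coefficients of $I_k(w,\cdot)$ have order $0$ as functions of $w$, and $I_k$ has order $k$.

Put $e_k:=F-I_k$. The function $w\mapsto e_k(w,\ell_v(w))$ has order $0$, and therefore
\begin{equation}\label{eq:timepoly}
e_k(w,\ell_v(w))=p_k(w)(v)+o(A),
\end{equation}
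where $p_k$ is a polynomial of degree less than $N$ with values in $\ell^\infty(V)$. Let $X$ be the union of the sets that Lemma \ref{lem:zeros} assigns to these $N+1$ polynomials for $T=\rho^{-\theta/8}$.

Now let $w_0,\Gamma,\Gamma'$ be as in the statement and put $a_k:=\|p_k(w_0)\|$. For $v\in V$, the continuous map
\[
v'\mapsto v'-\Gamma_2(v')+\ell_v(\Gamma_1(v'))=v+O(\rho^\eta)
\]
sends $2V$ into itself. By Brouwer's theorem it has a fixed point $\bar v=v+O(\rho^\eta)$, and $\Gamma(\bar v)$ lies on the leaf $\ell_v$. Since $\theta/8\ge\eta$, Lemma \ref{lem:zeros} and \eqref{eq:timepoly} give
\begin{equation}\label{eq:const-leaf}
e_k(\Gamma(\bar v))=p_k(w_0)(v)+O(\rho^\eta a_k)+o(A).
\end{equation}
On the other hand, $G-I_k\circ\Gamma$ has order $k$, so that
\begin{equation}\label{eq:on-section}
e_k\circ\Gamma=S_k+AU+o(A)\qquad\text{with some }S_k\in\Pi^{k+N}.
\end{equation}
Thus $S_k(\bar v)=O(a_k+A)$ for all $v\in V$. As $\bar v=v+O(\rho^\eta)$, the coefficients of $S_k$ are $O(a_k+A)$. Hence $S_k(\bar v)$ and $S_k(\ell_v(w_0))$ differ by $O(\rho^\eta(a_k+A))$. Combining this with \eqref{eq:timepoly}--\eqref{eq:on-section}, we find that
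\[
F(w_0,\cdot)-\big(I_k(w_0,\cdot)+S_k\big)=O(A+\rho^\eta a_k)\qquad\text{at all points }\ell_v(w_0),\ v\in V .
\]
The polynomial in brackets belongs to $\Pi^{k+N}$ and is reproduced by the corresponding interpolation operator. For $k<b+N^2$ this yields
\[
a_{k+N}\lesssim A+\rho^\eta a_k .
\]
Starting from $a_b\lesssim1$, after $N$ steps we arrive at the Jackson-type estimate
\[
a_k\lesssim A+\rho^{\eta N}\lesssim A\qquad\text{for }k=b+N^2 .
\]
For this $k$ the polynomials $S_k/A\in\Pi^K$ are bounded. By \eqref{eq:const-leaf}, \eqref{eq:on-section}, and the continuity of $U$,
\[
A^{-1}p_k(w_0)=A^{-1}S_k+U+o(1)\qquad\text{uniformly on }V .
\]
The same holds for $\Gamma'$ with some $S_k'\in\Pi^K$ and the same left-hand side. Hence $U-U'$ is the uniform limit of the polynomials $(S_k'-S_k)/A\in\Pi^K$.
\end{proof}

\section{Invariance of tangents under holonomy}\label{sec:transport}

We return to the setting of Section \ref{sec:prelim} and assume that the solution $\Phi$ is not smooth. By \ref{P5}, Section \ref{sec:approx} applies with the constants \eqref{eq:const}. We put $n_1:=\lceil2\lambda^{-1}\log(1/\rho)\rceil$. Then
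\begin{equation}\label{eq:times}
e^{-\lambda n_1}\le\rho^2\qquad\text{and}\qquad e^{\eps j}\le\rho^{-\eta/4}\quad\text{for }0\le j\le mn_1 .
\end{equation}

\subsection{Stable cylinders and good points}

A \textbf{frame} at $z\in M$ is a linear isomorphism $L:\R^{d-d_s}\to E^{cu}(z)$ with
\[
\rho^{1+\eta}|v|\le|Lv|\le\rho^{1-\eta}|v| .
\]
Frames at different points are compared as maps into $\R^{2d+1}$. Let $\sigma:=\rho^{1-\theta/2}$, identify $E^s(z)$ isometrically with $\R^{d_s}$, and define
\[
\Psi_{z,L}(w,v):=\exp_z(\sigma w+Lv),\qquad (w,v)\in B\times3V .
\]
Within distance $O(\sigma)$ of $z$, the stable leaves are, in normal coordinates, graphs over $E^s(z)$ with bounded derivatives and slope $O(\sigma^\theta)$, by \ref{P1} and \ref{P2}. In the chart $\Psi_{z,L}$, the leaf through $(0,v)$ is therefore the graph of a map $\ell_v$ with
\[
\|D\ell_v\|\lesssim\sigma^{1+\theta}\rho^{-1-\eta}\le\rho^{\theta/3-\eta}\le\rho^\eta,\qquad \|D^r\ell_v\|\lesssim_r\sigma^r\rho^{-1-\eta}\le\rho^{\eta r}\quad(r\ge2),
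\]
where we used $\theta\le1/3$. The $r$-th derivative of $\Phi$ along this graph is $O_r(\sigma^r)$. So $F=\Phi\circ\Psi_{z,L}$ and the $\ell_v$ form a foliated cylinder, with constants independent of $(z,L)$. We denote its exceptional set by $X_{z,L}$.

\begin{defi}\label{def:good}
A point $z\in M$ is \textbf{good} if for every frame $L$ at $z$ there are a point $z_0\in W^s_{\sigma/4}(z)$, a frame $L_0$ at $z_0$ with $\|L-L_0\|\le\rho^{1+2\eta}$, and a point $w_0\in B\setminus X_{z_0,L_0}$ within distance $\frac12\rho^{\theta/4}$ of the $w$-coordinate of $z$ in the chart $\Psi_{z_0,L_0}$. Otherwise $z$ is \textbf{bad}.
\end{defi}

For $Z\subset M$, let $\mathcal N_r(Z)$ be the union of the open leafwise balls of radius $r$ in $W^s$ around the points of $Z$.

\begin{lem}\label{lem:bad}
The set $\mathcal B$ of bad points satisfies $|\mathcal N_\rho(\mathcal B)\cap W^s_2(x)|\lesssim\rho^{\theta/10}$ for all $x\in M$.
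\end{lem}
\begin{proof}
Call two pairs $(z,L)$ and $(z_0,L_0)$ close if $z_0\in W^s_{\sigma/4}(z)$ and $\|L-L_0\|\le\rho^{1+2\eta}$. Choose a maximal family of pairs with base points in $W^s_3(x)$, no two of which are close. Frames lie in a ball of radius $\rho^{1-\eta}$ in a space of dimension at most $3d^2$, so the family has $O(\sigma^{-d_s}\rho^{-9\eta d^2})$ members.

Let $z\in W^s_3(x)$ be bad, and let $L$ be a frame for which the condition in Definition \ref{def:good} fails. The pair $(z,L)$ is close to a member $(z_0,L_0)$ of the family. The $w$-coordinate of $z$ lies in $\frac12B$, and the ball of radius $\frac12\rho^{\theta/4}$ around it must be contained in $X_{z_0,L_0}$. Since $\rho/\sigma=\rho^{\theta/2}$, the set $\mathcal N_\rho(\{z\})$ lies in the part of the local leaf through $z_0$ above $X_{z_0,L_0}$. This part has volume $O(\sigma^{d_s}\rho^{\theta/8})$. We sum over the family and use $\theta/8-9\eta d^2\ge\theta/10$.
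\end{proof}

The next lemma is the only place where the bound on the Jacobian is used.

\begin{lem}\label{lem:goodtime}
If $\rho$ is small, every ball of radius $\rho^{2/\theta}$ in $M$ contains a point $x$ such that $f^jx$ is good for some $j\in\{n_1,2n_1,\dots,mn_1\}$.
\end{lem}
\begin{proof}
Suppose that this fails for an open ball $Y$. Fix $z\in M$ and put
\[
Z:=f^{mn_1}(Y)\cap W^s_1(z),\qquad Z_i:=f^{-in_1}(Z),\qquad O_i:=f^{in_1}\big(\mathcal N_1(Z_i)\big).
\]
For $0\le i<m$ we have $Z_i\subset\mathcal B$, and \eqref{eq:times} gives $O_{i+1}\subset f^{in_1}(\mathcal N_\rho(Z_i))$. Take a maximal $1$-separated subset of $Z_i$ in the leaf metric. The balls of radius $2$ around its points cover $\mathcal N_\rho(Z_i)$. The balls of radius $1/3$ are disjoint and contained in $\mathcal N_1(Z_i)$. Lemma \ref{lem:bad} and the distortion bound in \ref{P3}, applied on each of the larger balls, therefore yield
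\[
|O_{i+1}|\lesssim\rho^{\theta/10}|O_i| .
\]
As $Z\subset O_m$ and $|O_0|\lesssim1$, we obtain $|Z|\lesssim\rho^{m\theta/10}$, uniformly in $z$. Now \eqref{eq:rates}, \eqref{eq:times}, and \ref{P3} imply
\[
\rho^{2d/\theta+1}\lesssim e^{-\eps mn_1}\vol(Y)\le\vol\big(f^{mn_1}Y\big)\lesssim\rho^{m\theta/10}.
\]
Since $m\theta/10>2d/\theta+1$, this is impossible for small $\rho$.
\end{proof}

\subsection{Transport along leaves}

The cross-sections will be discs whose backward iterates stay small and nearly flat. They are obtained by a graph transform, which is carried out in Appendix \ref{sec:app}.

\begin{lem}\label{lem:discs}
Let $L$ be a frame at $z$ and $j\le mn_1$. There is a smooth map $\psi:2V\to M$ with $\psi(0)=z$, $D\psi(0)=L$, and
\[
\|D^r(f^{-i}\circ\psi)\|_\infty\lesssim_r\rho^{(1-2\eta)r}\qquad\text{for }0\le i\le j,\quad r\ge1 .
\]
\end{lem}

\begin{thm}\label{thm:invariance}
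Let $x_\rho\to x$ and $y_\rho\to y$ in $M$ with $y_\rho\in W^s_1(x_\rho)$. Let $R$ and $R'$ be tangents at $(x_\rho)$ and $(y_\rho)$ along the same sequence of scales. Then
\begin{equation}\label{eq:invariance}
\Delta^K_{H_{x,y}h}R'(0)=\Delta^K_hR(0)\qquad\text{for all }h\in E^c(x)\text{ with }|h|\le1/K .
\end{equation}
The same holds for $W^u$ in place of $W^s$.
\end{thm}

\begin{proof}
The hypotheses are symmetric in $f$ and $f^{-1}$, so it suffices to treat $W^s$. By Lemma \ref{lem:goodtime} and \ref{P2}, we can move $x_\rho$ and $y_\rho$ by $O(\rho^2)$ so that $y_\rho\in W^s_2(x_\rho)$ and $z:=f^jx_\rho$ is good for some $j=j(\rho)\in[n_1,mn_1]$. This does not affect the tangents. By \eqref{eq:times}, the point $z':=f^jy_\rho$ satisfies $|z-z'|\le2\rho^2$.

Choose linear isometries $J:\R^{d_c}\to E^c(x_\rho)$ and $J^u:\R^{d_u}\to E^u(z)$. We may assume that $J\to J_\infty$. For $v=(c,u)$ put
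\[
Lv:=\rho\,\big(Df^jJc+J^uu\big),\qquad L'v:=\rho\,\big(\pr^c_{z'}Df^jJc+\pr^u_{z'}J^uu\big).
\]
By \eqref{eq:times} and \ref{P2}, these are frames at $z$ and $z'$, and $\|L-L'\|\lesssim\rho^{2\theta}\rho^{1-\eta}\le\rho^{1+2\eta}$. Let $\psi,\psi'$ be the corresponding discs from Lemma \ref{lem:discs}. Let $z_0,L_0,w_0$ be provided by Definition \ref{def:good} for $(z,L)$, and write $\Psi:=\Psi_{z_0,L_0}$.

We first check that $\Gamma:=\Psi^{-1}\circ\psi$ and $\Gamma':=\Psi^{-1}\circ\psi'$ are cross-sections near $w_0$. At $z$ and $z'$ the derivative of $\exp_{z_0}^{-1}$ differs by $O(\sigma)$ from the inclusion into $\R^{2d+1}$. The second derivatives of $\psi$ and $\psi'$ are $O(\rho^{2-4\eta})$. Hence
\[
\exp_{z_0}^{-1}\psi(v)=\exp_{z_0}^{-1}z+L_0v+O(\rho^{1+2\eta})\qquad\text{in }C^1(2V),
\]
and the same holds for $\psi'$. Since $z$ lies on the leaf through $z_0$, we have $\Psi^{-1}z=(w_z,O(\rho^\eta))$, where $|w_z|\le\frac12$ and $|w_z-w_0|\le\frac12\rho^{\theta/4}$. It follows that $D\Gamma$ is bounded and
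\[
\Gamma(v)=\big(w_z+O(\rho^{\theta/2}),\ v+O(\rho^\eta)\big).
\]
For $r\ge2$ we have $\|D^r\Gamma\|\lesssim_r\rho^{(1-2\eta)r-1-\eta}\le\rho^{\eta(r-1)}$. The same estimates hold for $\Gamma'$, as required.

Next we verify \eqref{eq:sections} for $F=\Phi\circ\Psi$. Iterating \eqref{eq:coh} gives
\[
F\circ\Gamma=\Phi\circ\psi=\Phi\circ f^{-j}\circ\psi+\sum_{i=1}^j\phi\circ f^{-i}\circ\psi .
\]
Since $j\lesssim\log(1/\rho)$, Lemma \ref{lem:discs} shows that the sum has order $1$, and hence order $b$. Further, $f^{-j}\circ\psi=x_\rho+\rho g$, where $g(0)=0$ and
\[
Dg(0)(c,u)=Jc+Df^{-j}J^uu\to J_\infty c,\qquad \|D^rg\|\lesssim_r\rho^{(1-2\eta)r-1}\quad(r\ge2).
\]
So $g$ has order $1$ and converges uniformly to $(c,u)\mapsto J_\infty c$. By \eqref{eq:compose}, the first identity in \eqref{eq:sections} holds with $U(c,u)=R(J_\infty c)$. In the same way $f^{-j}\circ\psi'=y_\rho+\rho g'$, and \ref{P4} gives
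\[
Dg'(0)(c,u)=Df^{-j}\pr^c_{z'}Df^jJc+o(1)\to H_{x,y}J_\infty c .
\]
Thus the second identity holds with $U'(c,u)=R'(H_{x,y}J_\infty c)$.

By Theorem \ref{thm:cylinder}, the function $R-R'\circ H_{x,y}$ agrees with an element of $\Pi^K$ on the unit ball of $E^c(x)$. Taking the $K$-th difference yields \eqref{eq:invariance}.
\end{proof}

\section{Regularity of solutions of the cohomological equation}\label{sec:proofs}

We now combine Theorem \ref{thm:invariance} with accessibility. A nonzero center difference of one tangent spreads over all of $M$, and this forces another tangent to grow too fast.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\Phi$ is not smooth. Fix $o\in M$ and $q$ as in Lemma \ref{lem:access}, and let $R$ be the tangent at $x_\rho\to x$ from Lemma \ref{lem:nontrivial}. By \ref{P1} and Lemma \ref{lem:separate}, there is a line in $T_xM$, with direction in $E^c(x)$, on which $R$ does not belong to $\Pi^K$. Hence there are $z\in T_xM$ and $h\in E^c(x)$ with
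\[
\delta:=\Delta^K_hR(z)\ne0\qquad\text{and}\qquad|h|\le K^{-1}C_H^{-2q}.
\]
After moving the base points we may assume $z=0$.

Join $x_\rho$ to $o$ by $q$-paths. Along a subsequence the paths converge to some $\gamma$, and tangents exist at all corners. Applying Theorem \ref{thm:invariance} to each leg, we obtain a tangent $R_o$ at the constant sequence $o$ with
\[
\Delta^K_{h_o}R_o(0)=\delta,\qquad h_o:=H_\gamma h,\qquad |h_o|\le K^{-1}C_H^{-q}.
\]
For $y\in M$ put
\[
\Omega(y):=\{H_{\gamma}h_o\mid\gamma\text{ is a $q$-path from $o$ to }y\}\subset E^c(y).
\]
These sets are nonempty, and the set-valued map $\Omega$ has compact graph. It is therefore upper semicontinuous, and by Fort's theorem \cite{For51} it is continuous at some point $y$. Fix $h_y\in\Omega(y)$ and, along a further subsequence, a tangent $R_y$ at the constant sequence $y$.

Let $t\in\N_0$ and $y_\rho:=\exp_y(\rho th_y)$. Then $R_y(th_y+\cdot)$ is a tangent at $(y_\rho)$. By the choice of $y$, there are $q$-paths $\gamma_\rho$ from $o$ to $y_\rho$ with $H_{\gamma_\rho}h_o\to h_y$. Applying Theorem \ref{thm:invariance} along a subsequence of these paths gives
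\[
\Delta^K_{h_y}R_y(th_y)=\delta .
\]
As $t$ was arbitrary, we obtain for every $l\in\N$
\[
\Delta^K_{lh_y}R_y(0)=\sum_{t_1,\dots,t_K=0}^{l-1}\Delta^K_{h_y}R_y\big((t_1+\dots+t_K)h_y\big)=l^K\delta .
\]
By \eqref{eq:tangent}, the left-hand side is bounded by $2^K\omega_{b+1}(R_y,l|h_y|)\lesssim l^b$. Since $K>b$ and $\delta\neq0$, this is a contradiction for large $l$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pert}]
Fix $\lambda>0$ smaller than the stable and unstable rates of $f_0$, fix $\Lambda>\log\sup_M\|Df_0^{\pm1}\|$, and define $\eps$ by equality in \eqref{eq:threshold}. The Jacobians of the iterates of $f_0$ are uniformly bounded. Hence, for one large $n$, all inequalities in \eqref{eq:rates} hold strictly for $f_0$ with $C=1$. The splitting persists and varies continuously under $C^1$ perturbations \cite{HPS77}, so they hold for this $n$ and all $f$ near $f_0$. By submultiplicativity they then hold for all $n$ with some $C$, and Theorem \ref{thm:main} applies.
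\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stab}]
By \cite[Thm.~A, Part~I]{Wil13}, the periodic cycle functionals vanish on $\phi$ if and only if $\phi=\Phi\circ f-\Phi+c$ with $\Phi$ continuous and $c\in\R$. Such a $\Phi$ is smooth by Theorem \ref{thm:main}. The functionals are continuous on $C^\infty(M)$, and $c$ is the integral of $\phi$ with respect to any invariant probability measure. Hence the range is closed, which proves (i).

By \cite[Thm.~A, Part~III]{Wil13}, a measurable solution over an accessible, center bunched, volume-preserving $C^2$ diffeomorphism agrees almost everywhere with a continuous one. Since $2\eps<\lambda$, an iterate of $f$ is center bunched, and (ii) follows from Theorem \ref{thm:main}.
\end{proof}

\appendix
\section{Proofs of two auxiliary lemmas}\label{sec:app}

\begin{proof}[Proof of Lemma \ref{lem:zeros}]
The coefficients of $p$ span a space whose dimension is bounded in terms of $N$ and $d$. In an Auerbach basis of this space, $\|p\|$ is comparable to the largest modulus of the components of $p$. So we may assume that $p$ is real-valued. Let $X$ be the union of the sets
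\[
\{w\in B\mid|\partial_iQ(w)|>T|Q(w)|\},
\]
where $1\le i\le d_s$ and $Q$ runs through $p$ and its partial derivatives. Consider a line parallel to the $i$-th axis. If $Q$ vanishes identically on it, the line misses this set. Otherwise $|\partial_iQ/Q|\le\sum_\zeta|w_i-\zeta|^{-1}$, where $\zeta$ runs through the fewer than $N$ complex roots of $Q$ on the line. The set then lies within distance $N/T$ of the roots and meets the line in measure at most $2N^2/T$. Fubini's theorem gives $|X|\lesssim_{N,d}T^{-1}$.

For $w_0\in B\setminus X$ we have $|\partial^\beta p(w_0)|\le T^{|\beta|}|p(w_0)|$ for every multi-index $\beta$, by induction on $|\beta|$. Taylor's formula at $w_0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:discs}]
On each tangent space we use the maximum of the norms of the three components. By $\|\cdot\|_{C^r}$ we mean the largest supremum of the operator norms of the derivatives of orders $0,\dots,r$ on the unit ball. For $0\le i\le j$ put
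\[
x_i:=f^{i-j}z,\qquad t_i:=\rho^{\eta/2}e^{-2\eps i},\qquad\kappa_i(\xi):=\exp_{x_i}(t_i\xi).
\]
By \eqref{eq:times}, $\rho^\eta\le t_i\le t_0=\rho^{\eta/2}$. With respect to $E^s\oplus E^{cu}$ we have
\[
\kappa_{i+1}^{-1}\circ f\circ\kappa_i(s,v)=\big(S_is+Q^s_i(s,v),\ T_iv+Q^{cu}_i(s,v)\big).
\]
The linear part is $e^{2\eps}Df(x_i)$, so that $\|S_i\|,\|T_i^{-1}\|\le\mu:=e^{-\eps}<1$. The remainders vanish at $0$ together with their first derivatives, and they are $O_r(t_0)$ in $C^r$. Fix $r\ge1$ and let $\rho$ be small.

We construct maps $\gamma_i$ from the unit ball of $E^{cu}(x_i)$ to $E^s(x_i)$ with $\gamma_i(0)=0$, $D\gamma_i(0)=0$, and $\|\gamma_i\|_{C^r}\le1$, starting from $\gamma_0=0$. Given $\gamma_i$, the inverse function theorem shows that $v\mapsto T_iv+Q_i^{cu}(\gamma_i(v),v)$ has an inverse $g_i$ on the unit ball with $\|g_i-T_i^{-1}\|_{C^r}\lesssim_rt_0$. In particular, $g_i$ maps the unit ball into the unit ball. Put
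\[
\gamma_{i+1}:=\big(S_i\gamma_i+Q^s_i(\gamma_i,\operatorname{id})\big)\circ g_i .
\]
Then $\gamma_{i+1}$ vanishes at $0$ together with its first derivative, and the chain rule gives $\|\gamma_{i+1}\|_{C^r}\le\mu+O_r(t_0)\le1$. The maps $\gamma_i$ and $g_i$ do not depend on $r$. The parametrizations $\Theta_i:=\kappa_i\circ(\gamma_i,\operatorname{id})$ satisfy $f^{-1}\circ\Theta_{i+1}=\Theta_i\circ g_i$.

Let $G_j:=\operatorname{id}$ and $G_i:=g_i\circ G_{i+1}$. If $\|G_{i+1}\|_{C^r}\le1$, then $\|G_i\|_{C^r}\le\mu+O_r(t_0)\le1$, so this bound holds for all $i$. Finally, we set $\psi(v):=\Theta_j(Lv/t_j)$. Then $\psi(0)=z$, $D\psi(0)=L$, and
\[
f^{i-j}\circ\psi=\Theta_i\circ G_i\circ(L/t_j).
\]
The maps $\Theta_i\circ G_i$ are uniformly bounded in $C^r$, and $\|L/t_j\|\lesssim\rho^{1-2\eta}$. This proves the lemma.
\end{proof}

\end{document}
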